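\documentclass[a4paper,11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\ord}{ord}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathscr A}
\newcommand{\cV}{\mathscr V}
\newcommand{\ph}{\varphi}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

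\title[Sections of punctured elliptic curves]{The section conjecture for punctured elliptic curves and twists of the Reichardt--Lind curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Section conjecture, rational points, anabelian geometry}
\maketitle

\begin{quotation}
\noindent\small{\bf Abstract} --- We show that all Selmer sections of the once punctured elliptic curves $y^2=x(x^2+ax+b)$ over $\bQ$ with $b<0$ are rational or cuspidal, whatever the rank, and we prove the same for all twists of the affine Reichardt--Lind curve. Together with the recently announced $p$-adic section conjecture this gives Grothendieck's section conjecture for these curves.
\end{quotation}

\setcounter{tocdepth}{1}{\scriptsize\tableofcontents}

\section{Introduction}

\noindent This note is about Galois sections of affine curves that have very few punctures and may have many rational points.

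\subsection{The section conjecture}
A curve $U$ over a field $k$ of characteristic $0$ is always smooth and geometrically connected, and $X$ denotes its smooth completion. We write $\pi_1(U/k)$ for the extension
\[
1\to\pi_1(U_{\bar k})\to\pi_1(U)\to\Gal_k\to 1 .
\]
A section \textbf{belongs to} a point $x\in X(k)$ if its image lies in a decomposition group of $x$. Such a section is called \textbf{geometric}, more precisely rational if $x\in U(k)$ and cuspidal otherwise.

\begin{conj}[Grothendieck \cite{Gr}]\label{conj:SC}
For a hyperbolic curve $U$ over a number field $k$, every section of $\pi_1(U/k)$ is geometric.
\end{conj}

A section $s$ over a number field is a \textbf{Selmer section} if $s\otimes k_v$ belongs to a point $x_v\in X(k_v)$ at each finite place $v$, and to a point of $U(\bR)$ at each real place. A recent preprint of OpenAI \cite{OAI} announces the $p$-adic section conjecture: over a finite extension of $\bQ_p$, every section of a projective curve of genus at least $2$ belongs to a rational point. This implies that all sections of hyperbolic curves are Selmer, see Lemma~\ref{lem:limit}. We use \cite{OAI} for nothing else, so that our results on Selmer sections do not depend on it.

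\subsection{Evidence for the section conjecture}
Stix \cite{Sx11} proved that the affine Reichardt--Lind curve
\[
2y^2=x^4-17,\qquad y\neq0,
\]
has no section over $\bQ$, not even a geometrically pro-$2$ one. He also treated twists on which a certain quaternion algebra gives a Brauer--Manin obstruction. Wittenberg \cite{Wi} then showed that the projective Reichardt--Lind curve has no section either. In general a puncture is needed in genus $1$, since the extension of the projective Selmer curve splits by \c{C}iperiani and Stix \cite{CS}.

These curves have no rational points. By Stoll \cite{Sto} Thm~8.6, see also \cite{HS}, Selmer sections are geometric on any curve with a nonconstant map to an abelian variety with finite Mordell--Weil and Tate--Shafarevich groups. This underlies the results on modular curves in \cite{OAI} and on Fermat curves in \cite{Zh}; for the affine Fermat curves see \cite{Ste1}. Finiteness results for the local points of Selmer sections, and the relation with the Chabauty--Kim method, can be found in \cite{BS} and \cite{BKL}.

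On an affine curve the points $x_v$ might fail to be integral at infinitely many places. If one assumes that this does not happen, and that no $x_v$ is a cusp, then Stix \cite{Sx15} shows that a Selmer section is geometric as soon as $U$ maps nontrivially to $\Gm$ over $\bQ$, or to the norm one torus of a CM extension. The same difficulty appears in the work of Hoshi \cite{Ho} and Steklov \cite{Ste2}, where the Galois representations coming from the Legendre family might be infinitely ramified.

\subsection{Outline of the paper}
For $a,b\in\bQ^\ast$ let $X_{a,b}$ be the projective curve of genus $1$ with affine equation $ay^2=x^4-b$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $U/\bQ$ be a curve with a nonconstant morphism to one of these curves:
\begin{enumerate}
\item $E-\{O\}$, for an elliptic curve $E:y^2=x(x^2+ax+b)$ with $b<0$;
\item $X_{a,b}-\{y=0\}$, for arbitrary $a,b\in\bQ^\ast$;
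\item the affine plane curve $ay^2=x^4-b$, for $a\neq0$ and $b>0$;
\item the affine plane curve $ax^m+by^n=1$, for $ab\neq0$ and even $m,n\geq4$;
\item the affine plane curve $y^2=g(x)$, for a separable $g\in\bQ[x]$ with three rational roots.
\end{enumerate}
Then every Selmer section of $\pi_1(U/\bQ)$ is geometric. Granting \cite{OAI}, Conjecture~\ref{conj:SC} holds for $U$.
\end{thm}

There is no assumption on Mordell--Weil ranks, on Tate--Shafarevich groups, or on the integrality of the section. Case (1) contains every elliptic curve over $\bQ$ whose $2$-torsion is rational. Cases (2) and (3) extend the section conjecture from the curve of \cite{Sx11} to larger open subsets, and (2) extends it to all twists, whether they have rational points or not. We work with the full fundamental group and claim no pro-$2$ refinement.

The proof depends on the real component to which the section belongs. The main work concerns bounded components, such as the oval of $E(\bR)$. For these we show in Section~\ref{sec:torus} that the integrality assumption in the result of Stix on norm one tori can be dropped as soon as the map to the torus has a multiple fibre over a rational point, see Theorem~\ref{thm:torus}. A section on an unbounded component lifts, over a totally real field, to a cover that maps to $\bP^1-\{0,1,\infty\}$. We treat this case in Section~\ref{sec:tripod} and deduce Theorem~\ref{thm:main} in Section~\ref{sec:app}.

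Section~\ref{sec:prelim} collects preliminaries. In Section~\ref{sec:hyp} we replace the Legendre family by hypergeometric families with finite local monodromy, whose Galois representations are automatically finitely ramified. In Section~\ref{sec:sc} potential modularity turns these representations into an abelian variety, and we show that this abelian variety determines the local point, up to bounded ambiguity, at every supercuspidal place. The use of modularity to pass from descent data to an abelian variety goes back to Helm and Voloch \cite{HV}, see also \cite{PVZ}. Alp\"oge \cite{Al} has applied potential modularity to families of $\GL_2$-type in work on the effective Mordell problem.

\section{Preliminaries on sections}\label{sec:prelim}

In this section $U/k$ is a hyperbolic curve and $s$ is a section of $\pi_1(U/k)$.

\subsection{Neighbourhoods}
The open subgroups of $\pi_1(U)$ containing $s(\Gal_k)$ correspond to geometrically connected covers $U'\to U$, the \textbf{neighbourhoods} of $s$. Those whose completion $X'$ has genus at least $2$ are cofinal. The following limit argument is due to Nakamura and Tamagawa.

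\begin{lem}\label{lem:limit}
If $\varprojlim X'(k)\neq\emptyset$, then $s$ is geometric. In particular, granting \cite{OAI}, all sections of hyperbolic curves over number fields are Selmer.
\end{lem}
\begin{proof}
Let $D\subseteq\pi_1(U)$ be the decomposition group of a point of the completed universal cover that lies above a point of the limit. Each $D\cap\pi_1(U')$ surjects onto $\Gal_k$. By compactness so does $D\cap s(\Gal_k)$, and thus $s(\Gal_k)\subseteq D$.

Over a $p$-adic field the sets $X'(k)$ are compact, and they are nonempty by \cite{OAI}, so the limit is nonempty. At real places we use the real section conjecture, see \cite{Mo} \S3 and \cite{Sx13} \S16.1.
\end{proof}

From now on $k$ is a number field and $s$ is Selmer. Its local points $x_v$ at finite places are unique, because points of a projective $p$-adic curve $X'$ of positive genus are determined by their sections. Base changes of $s$, lifts of $s$ to finite \'etale covers, and images of $s$ under nonconstant maps are again Selmer, with the corresponding local points.

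If $x_v\in U$ and an embedding $\iota:\bar k\to\bar k_v$ is given, then there is a path from the base point to $x_v$ that carries $s\otimes k_v$ to the section of $x_v$. For every local system $\mathscr F$ on $U$ it identifies $s^\ast\mathscr F$ with the fibre at $x_v$, compatibly with $\Gal_{k_v}$. We call it the \textbf{path at $\iota$}.

\subsection{Totally real covers}\label{sec:trcovers}
Let $U'\to U$ be finite \'etale, not necessarily connected. If $\Gal_{k'}$ fixes an element of the finite $\Gal_k$-set $s^\ast U'$, then this element defines a lift of $s\otimes k'$ to a geometrically connected component of $U'_{k'}$. At a real place, $s^\ast U'$ is the fibre above a real point to which $s$ belongs. Thus, if $k$ is totally real and all these fibres consist of real points, then the splitting field of $s^\ast U'$ is totally real.

If $U'\to U$ is a torsor under a finite commutative group scheme, we can instead twist it by the class of $s^\ast U'$. Then $s$ lifts to a component of the twist over $k$ itself.

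\subsection{Local points in a finite subscheme}

\begin{prop}\label{prop:stoll}
If there is a finite subscheme $Z\subset X$ with $x_v\in Z(k_v)$ for a set of places of density $1$, then $s$ is geometric.
\end{prop}
\begin{proof}
Let $X'$ be the completion of a neighbourhood, of positive genus, and let $Z'$ be the preimage of $Z$. The local points of $s$ on $X'$ survive finite descent \cite{HS}. By \cite{Sto} Thm~8.2, an adelic point of $X'$ that survives finite abelian descent and lies in $Z'$ at a set of places of density $1$ comes from $Z'(k)$. So the finite sets $Z'(k)$ are nonempty and Lemma~\ref{lem:limit} applies.
\end{proof}

Consequently, in order to show that $s$ is geometric we may enlarge $k$, lift $s$ to a finite \'etale cover, or push it forward along a nonconstant map to a hyperbolic curve.

\subsection{Kummer characters}
A unit $u$ on $U$ has a value $u(s)\in\rH^1(k,\hat\bZ(1))$, the pullback of its Kummer class. If $u(x_v)\neq0,\infty$, then $u(s)$ restricts at $v$ to the class of $u(x_v)$. For a number field $K$ and $\alpha\in\rH^1(K,\hat\bZ(1))$ we call the restriction $\kappa_\alpha:\Gal_{K(\mu_\infty)}\to\hat\bZ(1)$ the \textbf{Kummer character} of $\alpha$.

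\begin{lem}\label{lem:kummer}
Let $w_K$ be the number of roots of unity in $K$. If $\kappa_\alpha$ is trivial, then $\alpha^{w_K}=1$. If $\delta\in K^\ast$ and the $\ell$-adic component of $\kappa_\delta$ is trivial for one prime $\ell$, then $\delta$ is a root of unity.
\end{lem}
\begin{proof}
The kernel of restriction on $\ell$-components is $\rH^1(K(\mu_\infty)/K,\bZ_\ell(1))$. As the Galois group is abelian, this kernel is killed by all $\chi_{\rm cyc}(\sigma)-1$, hence by $w_K$. For the second claim note that $K^\ast$ is free abelian modulo torsion.
\end{proof}

\section{Hypergeometric abelian schemes}\label{sec:hyp}

\subsection{The families}
Let $T=\bP^1-\{0,1,\infty\}$ with coordinate $t$. Let $e$ be either $2$ or an odd integer $\geq3$. We attach to $e$ the following data.
\[
\begin{array}{c|c|c|c}
 & N & (a_0,a_1,a_t,a_\infty) & r\\ \hline
e=2 & 24 & (11,\,17,\,1,\,19) & 3\\
e\text{ odd} & 2e & (e+2,\,2,\,e,\,-4) & e
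\end{array}
\]
The $a_i$ are nonzero in $\bZ/N\bZ$ and have sum $0$. The elements $a_0+a_t$, $a_1+a_t$ and $a_\infty+a_t$ have orders $e$, $2e$ and $2r$. Moreover, with $\{\cdot\}$ the fractional part,
\begin{equation}\label{eq:hodge}
\sum_i\{ha_i/N\}=2\qquad\text{for all }h\in(\bZ/N\bZ)^\ast .
\end{equation}
Indeed, for $e=2$ the set of the $ha_i$ is $\{1,11,17,19\}$ or $\{5,7,13,23\}$. For odd $e$ and $\theta=\{h/e\}$ the sum is $\{\theta+\frac12\}+\theta+\frac12+\{-2\theta\}=2$. Quadruples with property \eqref{eq:hodge} are familiar from Hodge classes on Fermat surfaces \cite{AS}.

The equation
\[
w^N=x^{a_0}(1-x)^{a_1}(x-t)^{a_t}
\]
defines a smooth projective family of curves with $\mu_N$-action over $T_{\bZ[1/N]}$. Let $\zeta$ be a primitive $N$-th root of unity, $L=\bQ(\zeta)$, and $L^+$ its real subfield. Let $A\to T_\bQ$ be the part of the relative jacobian on which $\mu_N$ acts by faithful characters, with the induced polarisation. The ring $\mathcal O_L$ acts on $A$ over $L$, the ring $\mathcal O_{L^+}$ acts over $L^+$, and the Rosati involution is complex conjugation on $L$.

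The homology $H$ of the fibres of $A$ is a local system of rank $2$ over $L$. For every embedding $L\subset\bC$ it is a Gauss hypergeometric system with the following classical properties, see \cite{DM} \S\S2, 9 and \cite{BH}.
\begin{itemize}
\item[(H1)] It is irreducible, since no $a_i$ is divisible by $N$. By \eqref{eq:hodge} its Hodge numbers are $(1,1)$, so its invariant hermitian form is indefinite.
\item[(H2)] The local monodromies are semisimple. At $0$ (resp.\ $1$) the eigenvalues are $1$ and a root of unity of order $e$ (resp.\ $2e$). At $\infty$ they are $N$-th roots of unity whose ratio has order $2r$.
\end{itemize}
By (H1) the monodromy group is infinite. The identity component of its Zariski closure is semisimple by \cite{De} 4.2.9, hence equal to $\mathrm{SL}_2$. In particular $A$ is not isotrivial, and $H$ stays absolutely irreducible on every finite cover.

For a place $\lambda\mid2$ of $L$, or of a larger coefficient field, let $\cV_\lambda$ be the $\lambda$-adic Tate module of $A$. It is a local system of rank $2$ that extends to $T_{\mathcal O_L[1/N]}$. We set
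\[
\gamma=4t(1-t).
\]

\begin{lem}\label{lem:mod2}
Let $e$ be odd. The semisimplification of $\cV_\lambda$ modulo $\lambda$ is a sum of two characters of $\pi_1(T_L)$. Their ratio is the character of the torsor $\sqrt[e]{\gamma}$, composed with an embedding $\mu_e\subset\bar\bF_2^\ast$.
\end{lem}
\begin{proof}
The Frobenius trace at a point $t\in T(\bF_q)$ is
\[
-\sum_{x\in\bF_q}\chi\big(x(1-x)\big)\,\phi\big(x(x-t)\big),
\]
with $\chi$ an $e$-th power residue character and $\phi$ the quadratic one. Modulo $2$ this is the sum of $\chi(x(1-x))$ over $x\neq t$. In the sum over all $x$, the terms for $x$ and $1-x$ cancel unless $x=1/2$. So the trace is congruent to $\chi(t(1-t))+\chi(1/4)$. The two characters are distinct, and we conclude by Chebotarev's theorem and the linear independence of traces of irreducible representations.
\end{proof}

\subsection{Descent to a family of $\GL_2$-type}
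Let $F\supseteq L^+$ be a totally real number field. A projective curve $C/F$ with a nonconstant function $t$ is \textbf{adapted} if, up to constant factors, $t$ is an $e$-th power and $1-t$ is a $2e$-th power, and if all poles of $t$ have order divisible by $N$. Then $C$ has genus at least $2$. By (H2) the pullback of $A$ has trivial local monodromy. It therefore extends to an abelian scheme over $C$, again denoted by $A$. We write $\End^0$ and $\Hom^0$ for morphisms up to isogeny.

\begin{prop}\label{prop:gl2}
For an adapted curve $C/F$ there are a number field $M\supseteq L$ and an abelian scheme $\cA\to C$ of relative dimension $[M:\bQ]$ with $M\subseteq\End^0(\cA)$, such that:
\begin{enumerate}
\item over $\bar F$, the scheme $\cA^2$ is $M$-linearly isogenous to $A\otimes_{L^+}M$;
\item over $F(\zeta)$ and for $\lambda\mid2$, the Tate module $V_\lambda(\cA)$ is a twist of $\cV_\lambda$ by a character of $\Gal_{F(\zeta)}$ of finite order.
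\end{enumerate}
\end{prop}
\begin{proof}
By (H2) the system $\bigwedge^2_LH$ becomes constant after adjoining $\sqrt[e]{t}$ and $\sqrt[2e]{1-t}$, so it is constant on $C(\bC)$. By (H1) it is isomorphic to $L(1)$ as a variation of Hodge structures. The determinant thus gives an $L$-linear isomorphism $H\cong\Hom_L(H,L(1))$, while the polarisation gives an antilinear one. Their quotient is an antilinear automorphism $j$ of the variation $H$. By absolute irreducibility, the $L^+$-linear endomorphisms of the local system $H$ form the quaternion algebra $D=L\oplus Lj$ over $L^+$. By \cite{De} 4.4.3 we find $D=\End^0_{L^+}(A_{\bar F})$.

We now twist, in the manner of Ribet \cite{Ri}. The group $\Gal_F$ acts on $D\otimes_{L^+}L\cong\mathrm M_2(L)$ through a finite subgroup of $\mathrm{PGL}_2(L)$. By Tate's theorem, see \cite{Se} \S6, this action lifts to a representation $\tau:\Gal_F\to\GL_2(M)$ with finite image, for a suitable $M\supseteq L$. The map $\sigma\mapsto\tau(\sigma)^{-1}$ is a cocycle with values in the geometric automorphisms of $A\otimes_{L^+}M$ up to isogeny. On the corresponding twist all of $\mathrm M_2(M)$ is defined over $F$, so the twist is of the form $\cA^2$. This proves (1).

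Over $F(\zeta)$ the scheme $A\otimes_LM$ is a factor of $A\otimes_{L^+}M$, cut out by an idempotent of rank $1$. The geometric $M$-linear maps from $\cA$ to $A\otimes_LM$ form a line over $M$, and the Galois action on this line is the character in (2).
\end{proof}

\section{Supercuspidal places}\label{sec:sc}

Let $C/F$ be adapted and let $s$ be a Selmer section of $\pi_1(C/F)$. We denote its local points by $c_w$ and set $t_w=t(c_w)$. For every finite place $\lambda$ of $M$ we obtain a representation
\[
\rho_\lambda=s^\ast V_\lambda(\cA):\Gal_F\to\GL_2(M_\lambda),
\]
whose restriction to $\Gal_{F_w}$ is $V_\lambda(\cA_{c_w})$. A finite place $v\nmid2$ is \textbf{supercuspidal} for $s$ if $\rho_\lambda|_{\Gal_{F_v}}$ is absolutely irreducible for all $\lambda\mid2$.

\subsection{Two criteria}

\begin{lem}\label{lem:criteria}
A finite place $v\nmid2$ with $t_v\in T$ is supercuspidal in each of the following cases.
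\begin{enumerate}
\item The number $e$ is prime, $v\nmid N$, $\mu_r\not\subset F_v$, and $\ord_v(t_v)$ is negative and prime to $r$.
\item The number $e$ is odd, $\zeta\notin F_v$, and $\gamma(t_v)$ is not an $e$-th power in $F_v(\zeta)$.
\end{enumerate}
\end{lem}
\begin{proof}
Otherwise some $\rho_\lambda|_{\Gal_{F_v}}$ with $\lambda\mid 2$ is triangular over $\bar M_\lambda$. Let $\ph$ be the ratio of its diagonal characters. By Proposition~\ref{prop:gl2}(2), the restriction of $\ph$ to $\Gal_{F_v(\zeta)}$ can be computed from the fibre of $\cV_\lambda$ at $t_v$.

(1) The point $t_v$ meets $\infty$ with multiplicity $-\ord_v(t_v)$. By Abhyankar's lemma, inertia at $v$ acts tamely on the fibre, through this power of the local monodromy at $\infty$. By (H2) the order of $\ph$ on inertia is divisible by $r$. But a tame character of inertia that extends to $\Gal_{F_v}$ has order dividing $\mathrm Nv-1$, which is prime to $r$.

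(2) By Lemma~\ref{lem:mod2} the reduction of $\ph^{\pm1}$ on $\Gal_{F_v(\zeta)}$ is the character of $\sqrt[e]{\gamma(t_v)}$, which is nontrivial of odd order. The generator of $\Gal(F_v(\zeta)/F_v)$ fixes $\gamma(t_v)$ and inverts $\mu_e$, so it inverts this character. On the other hand it fixes the restriction of $\ph$, a contradiction.
\end{proof}

\subsection{Reminder on Tate's theorems}
Let $P,Q$ be abelian varieties over $F_w$, with $w\mid p$, that have potentially good reduction and an action of $M$ up to isogeny. Choose a finite Galois extension $\Omega/F_w$ over which they have good reduction, with special fibres $P_0,Q_0$, and set
\[
h(P,Q)=\Hom^0_M(P_0,Q_0)^{\Gal(\Omega/F_w)}.
\]
Tate's theorem over finite fields, see \cite{Ta66} and for $\ell=p$ \cite{WM}, yields
\begin{align}
h(P,Q)\otimes\bQ_\ell&=\Hom_{M,\Gal_{F_w}}(V_\ell P,V_\ell Q)\qquad(\ell\neq p),\label{eq:tatel}\\
h(P,Q)\otimes\bQ_p&=\Hom^0_M(P_0[p^\infty],Q_0[p^\infty])^{\Gal(\Omega/F_w)}.\label{eq:tatep}
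\end{align}
Moreover $V_\ell P$ is a semisimple $\Gal_{F_w}$-module for $\ell\ne p$.

\subsection{The abelian variety of a section}
The proof of the next result follows the method of Taylor \cite{Tay}.

\begin{prop}\label{prop:B}
If $s$ has a supercuspidal place, then there is an abelian variety $B/F$ with $\End^0_M(B)=M$ and $V_\lambda(B)\cong\rho_\lambda$ for all $\lambda$.
\end{prop}
\begin{proof}
We spread out $\cA\to C$. Because $C$ is proper, $\cA_{c_w}$ has good reduction for almost all $w$. For these $w$ the characteristic polynomial of Frobenius lies in $M[X]$ and is independent of $\lambda$.

At a real place, $s$ belongs to a real point $c$. The invariants of complex conjugation in $\rH_1(\cA_c(\bC),\bQ)$ have dimension $1$ over $M$, and they span the real Lie algebra of $\cA_c$. So $\rho_\lambda$ is totally odd, and the Lie algebra of $\cA$ is locally free of rank $1$ over $M\otimes\mathcal O_C$. Thus the semisimplifications of the $\rho_\lambda$ form a totally odd weakly compatible system with the Hodge--Tate weights of an elliptic curve.

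Let $v\mid p$ be supercuspidal. The kernel of the monodromy operator is a subrepresentation, so $\cA_{c_v}$ has potentially good reduction. From \eqref{eq:tatel} with $\ell=2$ we get $h(\cA_{c_v},\cA_{c_v})=M$. Hence $\rho_\lambda$ is absolutely irreducible for all $\lambda\nmid p$.

By \cite{BLGGT} Thm~5.4.1, an irreducible, regular, totally odd, essentially self-dual weakly compatible system over $F$ becomes cuspidal automorphic over a totally real Galois extension $F'/F$. In rank $2$ essential self-duality is automatic. Let $F''$ be the fixed field of a decomposition group of $v$ in $\Gal(F'/F)$. By solvable descent, \cite{BLGGT} Lem~2.2.2, our system comes over $F''$ from a Hilbert cusp form of parallel weight $2$. The field $F''$ has a place with completion $F_v$, and there the form is supercuspidal by local--global compatibility, \cite{BLGGT} Thm~2.1.1. It therefore transfers to a Shimura curve over $F''$. Fix $\lambda\mid2$. By \cite{Ca}, up to a twist of finite order, $\rho_\lambda|_{\Gal_{F''}}$ occurs in the Tate module of the jacobian of this curve. By Weil restriction and Frobenius reciprocity, $\rho_\lambda$ occurs in the Tate module of an abelian variety $J/F$.

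Let $B$ be an $M$-simple factor of $J\otimes M$ such that $\rho_\lambda$ occurs in $V_\lambda(B)$. Let $M'$ be the centre of the division algebra $\Delta=\End^0_M(B)$. By Faltings \cite{Fa}, the isotypic components of $V_\lambda(B)\otimes\bar M_\lambda$ correspond bijectively to the $M$-embeddings $M'\to\bar M_\lambda$. Their Frobenius traces are the images of elements of $M'$. One component is $\rho_\lambda^{\oplus n}$, so these elements lie in $M$, and all components are isomorphic. Hence $M'=M$ and $\dim_M\Delta=n^2$. At a real place $\Delta$ acts on the invariants of complex conjugation in $\rH_1(B(\bC),\bQ)$, which have dimension $n$ over $M$. So $n=1$. By \cite{Fa} again, $V_\mu(B)$ is absolutely irreducible for every place $\mu$ of $M$. It has the same traces as $\rho_\mu$ and is therefore isomorphic to it.
\end{proof}

\subsection{Rigidity}
We fix $B$ as in Proposition~\ref{prop:B} and, for all primes $\ell$, an $M$-linear isomorphism of $\Gal_F$-modules $g_\ell:s^\ast V_\ell(\cA)\to V_\ell(B)$. Let $F'/F$ be any finite extension and $R=\End^0_M(B_{F'})$. A finite place $w\nmid2$ of $F'$ is \textbf{rigid} if $B$ has potentially good reduction at $w$ and
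\[
R\otimes\bQ_2=\End_{M,\Gal_{F'_w}}(V_2B).
\]
For $F'=F$ all supercuspidal places are rigid. We identify $s^\ast V_\ell(\cA)$ with $V_\ell(\cA_{c_w})$ by the path at an embedding $\iota:\bar F\to\bar F'_w$.

\begin{lem}\label{lem:rigid}
If $w$ is rigid, then there is an $M$-linear isogeny $f:\cA_{c_w}\to B_{F'_w}$ such that $V_\ell(f)\in(R\otimes\bQ_\ell)^\ast g_\ell$ for all $\ell$.
\end{lem}
\begin{proof}
Set $P=\cA_{c_w}$ and $Q=B_{F'_w}$, and let $w\mid p$. Because of $g_2$, also $P$ has potentially good reduction. By \eqref{eq:tatel} and rigidity we have $h(Q,Q)=R$. The space $h(P,Q)\otimes\bQ_2$ contains the isomorphism $g_2$. As invertibility is a Zariski open condition, $h(P,Q)$ contains an isogeny $f_0$, and then $h(P,Q)=Rf_0$. For $\ell\neq p$ we get $V_\ell(f_0)\in(R\otimes\bQ_\ell)^\ast g_\ell$.

By \cite{Ta67} Thm~4, the map $g_p$ comes from a Galois invariant quasi-isogeny of $p$-divisible groups over $\mathcal O_\Omega$. By \eqref{eq:tatep} its reduction is $u^{-1}f_0$ for some $u\in(R\otimes\bQ_p)^\ast$. Since $R$ acts on $Q$ itself, $ug_p$ is a quasi-isogeny of $p$-divisible groups over $\mathcal O_\Omega$, and it lifts $f_0$. After multiplication by an integer it is an isogeny. The theorem of Serre and Tate, \cite{Ka} Thm~1.2.1, and Grothendieck's existence theorem now lift $f_0$ to an isogeny $f$ over $\mathcal O_\Omega$ with $V_p(f)=ug_p$. Because $f_0$ is Galois invariant, $f$ is defined over $F'_w$.
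\end{proof}

\begin{cor}\label{cor:finite}
There is a finite subscheme of $C_{F'}$ that contains $c_w$ for all rigid places $w$. In particular these points are algebraic.
\end{cor}
\begin{proof}
The lattices $V_\ell(f)(T_\ell\cA_{c_w})$ are stable under $\Gal_{F'}$, because $s^\ast T_\ell(\cA)$ is stable and $R$ commutes with $\Gal_{F'}$. So $\cA_{c_w}$ is the base change of an abelian variety that is $F'$-isogenous to $B$. There are finitely many of those by \cite{Fa}, and each has finitely many classes of geometric polarisations of given degree by \cite{NN}. The moduli map of $\cA\to C$, for any choice of polarisation, is nonconstant and so has finite fibres.
\end{proof}

For supercuspidal places we need a bound that is independent of the field and of the section. The field $M$ depends on both, so we return to the family $A$.

\begin{prop}\label{prop:uniform}
There is a number $d$, depending only on $e$, with the following property. Let $v$ range over the supercuspidal places of $s$ with $t_v\in T$, and let $\iota$ range over the $F$-embeddings $\bar F\to\bar F_v$. Then the numbers $\iota^{-1}(t_v)\in\bar F$ take at most $d$ values.
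\end{prop}
\begin{proof}
Let $d$ bound the size of the fibres of the map from $T$ to the coarse moduli space of polarised abelian varieties that is defined by $A$. For two pairs $(v,\iota)$ and $(v',\iota')$ set $c=\iota^{-1}(c_v)$ and $c'=\iota'^{-1}(c_{v'})$. It suffices to show that $A_c$ and $A_{c'}$ are isomorphic as polarised abelian varieties.

The paths at $\iota$ and $\iota'$ combine to a path from $c$ to $c'$. It induces $L^+$-linear isomorphisms $\beta_\ell:V_\ell(A_c)\to V_\ell(A_{c'})$ that respect the Tate lattices and the Weil pairings. We apply Lemma~\ref{lem:rigid} with $R=M$ at both embeddings. It shows that on the $V_\ell(\cA)$ the path acts by a single $M$-linear quasi-isogeny $\cA_c\to\cA_{c'}$, up to factors in $(M\otimes\bQ_\ell)^\ast$. By Proposition~\ref{prop:gl2}(1) there is thus a nonzero element of $\Hom^0_{L^+}(A_c,A_{c'})\otimes_{L^+}M$ that is an $M\otimes\bQ_\ell$-multiple of $\beta_\ell\otimes1$ for every $\ell$. Applying a suitable $L^+$-linear form $M\to L^+$ we obtain
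\[
0\neq\ph\in\Hom^0_{L^+}(A_c,A_{c'}),\qquad V_\ell(\ph)=u_\ell\beta_\ell\quad\text{with }u_\ell\in L^+\otimes\bQ_\ell .
\]
Let $\ph^\dagger$ be the adjoint with respect to the polarisations. Then $\ph^\dagger\ph$ is nonzero and acts as $u_\ell^2$ on $V_\ell(A_c)$. So it lies in $L^+$ and is a square at all finite places, hence a square in $L^+$. After rescaling $\ph$ we have $u_\ell^2=1$ for all $\ell$. Then $u_\ell$ is a unit of $\mathcal O_{L^+}\otimes\bZ_\ell$, so $\ph$ respects the Tate lattices and is an isomorphism. It respects the polarisations because $\ph^\dagger\ph=1$.
\end{proof}

\section{Curves over a norm one torus}\label{sec:torus}

We call a geometric fibre of a nonconstant map of curves \textbf{$m$-divisible} if all its points have multiplicity divisible by $m$. An empty fibre is allowed.

\begin{thm}\label{thm:torus}
Let $K$ be a totally imaginary quadratic extension of a totally real number field $k$, and let $S/k$ be its norm one torus. Let $U/k$ be a hyperbolic curve with a nonconstant morphism $z:U\to S$ whose fibre over some point of $S(k)$ is $e$-divisible for some $e\geq2$. Then every Selmer section $s$ of $\pi_1(U/k)$ is geometric.
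\end{thm}

\subsection{The tower of roots}
We may assume that $e$ is prime and that the point is $1$. Let $N$, $r$ and $d$ be the numbers attached to $e$, and note that $2r\mid N$. We identify $S_K$ with $\Gm$, so that $z$ is a unit on $U_K$.

Let $U_n\to U$ be the pullback of the $n$-th power map of $S$. It comes with a map $z_n:U_n\to S$ such that $z_n^n=z$. At every real place $S(\bR)$ is the unit circle, which contains all complex $n$-th roots of its elements. By Section~\ref{sec:trcovers} the splitting field $k_n$ of
\[
I_n=s^\ast U_n
\]
is therefore totally real. Replacing $k$, $U$, $z$ by $k_2$, a component of $U_2$, and $z_2$, we may assume that the fibres of $z$ over both $1$ and $-1$ are $e$-divisible.

If $v$ is inert in $K$, then the boundary of $S$ has no $k_v$-point. So $z_v=z(x_v)$ lies in $S(k_v)$ and is a unit. Let $p$ be the residue characteristic of $v$. We call a pair $(v,m)$ \textbf{admissible} if
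\begin{itemize}
\item[(i)] $v$ is unramified over $\bQ$ and inert in $K$, and $p\nmid mN$;
\item[(ii)] there is an unramified extension $\Lambda_0/k_v$ of odd degree, with residue field of cardinality $q_0\equiv-1\bmod mN$, such that $z_v$ is an $m$-th power in $S(\Lambda_0)$.
\end{itemize}
The group $S(\Lambda_0)$ is the product of a cyclic group of order $q_0+1$ and a pro-$p$ group.

\begin{prop}\label{prop:admissible}
If $(v,m)$ is admissible, then $z_v$ is algebraic. If we view $z_v$ in $\bar k$ by an embedding $\iota:\bar k\to\bar k_v$, then the Kummer character of $z(s)/z_v$ on $\Gal_{K(z_v,\mu_\infty)}$ takes at most $2d$ values modulo $m$.
\end{prop}
\begin{proof}
Since $2m$ divides $q_0+1$, replacing $z$ by $-z$ affects neither the hypothesis nor the claim. So we may assume $z_v\not\equiv1\bmod v$.

\textit{Step 1: an adapted curve.} Set $n=pm$ and $\theta=\zeta_p+\zeta_p^{-1}$. The field $F=k_nL^+(\theta)$ is totally real and Galois over $k$. An element $i_0\in I_n$ defines a lift of $s\otimes F$ to a component of $U_{n,F}$. The function
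\[
t=\frac{z_n+z_n^{-1}-\theta}{2-\theta},\qquad 1-t=-\frac{(z_n-1)^2}{(2-\theta)\,z_n},
\]
is regular on $U_n$ and defined over $F$. The fibres of $z_n$ over $\mu_n$ are $e$-divisible. Hence the zeros of $t$ have order divisible by $e$, and those of $1-t$ have order divisible by $2e$. Adjoining $\sqrt[e]{t}$, $\sqrt[2e]{1-t}$ and $\sqrt[N]{z_n}$ thus defines an \'etale torsor under $\mu_e\times\mu_{2e}\times S[N]$. The section lifts to a component of a twist of this torsor. The completion $C/F$ of that component is adapted, and it carries a Selmer section $s'$.

\textit{Step 2: every place $v'\mid v$ of $F$ is supercuspidal for $s'$.} A torsor under $S[p]$ is either trivial or connected. So $z_v$ has an $n$-th root in $S(\Lambda)$ for an extension $\Lambda/\Lambda_0$ of degree $1$ or $p$. The residue field of $\Lambda$ has odd degree over that of $k_v$, and its cardinality is $-1$ modulo $mN$. The extension $\Lambda(\zeta_p)/\Lambda$ is totally ramified of degree $p-1$. Hence there is a Frobenius element $\tau\in\Gal_\Lambda$ that inverts $\mu_{nN}$. It is nontrivial on $K$, so it fixes $S[n]$, and therefore all $n$-th roots of $z_v$ as points of $S$. As $I_n$ is locally the set of these roots, $\tau$ fixes $F_{v'}$. This shows $\mu_r\not\subset F_{v'}$.

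We also have $k_v(\theta)\subseteq F_{v'}\subseteq\Lambda(\mu_{nN})$, and $2-\theta$ is a uniformiser of $k_v(\theta)$. So $\ord_{v'}(2-\theta)$ divides $2p$ and is prime to $r$. At the local point of $s'$ the value of $z_n$ is an $n$-th root of $z_v$, hence a unit that is not congruent to $1$. It follows that $\ord_{v'}(t_{v'})=-\ord_{v'}(2-\theta)$, and Lemma~\ref{lem:criteria}(1) applies. By Proposition~\ref{prop:B} and Corollary~\ref{cor:finite} the number $t_{v'}$ is algebraic, and so is $z_v$.

\textit{Step 3: comparing the places above $v$.} The path at $\iota$ gives a $\mu_n$-equivariant bijection $i\mapsto y_i$ from $I_n$ to the set of $n$-th roots of $z_v$ in $\bar k$. At the local point of $s'$ at $\iota$, the function $z_n$ has the value $\iota(y_{i_0})$. Let $\sigma\in\Gal_{K(z_v,\mu_\infty)}$. The path at $\iota\sigma$ is the action of $s(\sigma)$ followed by the path at $\iota$. So at $\iota\sigma$ the value of $z_n$ is $\iota(y_{\sigma i_0})$. Its preimage under $\iota\sigma$ is
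\[
\sigma^{-1}(y_{\sigma i_0})=\kappa_{z(s)}(\sigma)\,\kappa_{z_v}(\sigma)^{-1}\,y_{i_0},
\]
with the Kummer characters taken modulo $n$. By Step 2 and Proposition~\ref{prop:uniform}, the function $t$ takes at most $d$ values on these numbers. Since $t$ has degree $2$ in $z_n$, there are at most $2d$ of them.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:torus}}
For each $m\geq1$ choose, by Chebotarev's theorem, a place $v=v(m)$ that is unramified over $\bQ$, prime to $mN$, and whose Frobenius in the CM extension $Kk_m(\mu_{mN})$ of $k$ is complex conjugation. Then $v$ is inert in $K$ and $\mathrm Nv\equiv-1\bmod mN$. It splits completely in $k_m$, so $z_v$ is an $m$-th power in $S(k_v)$. Thus $(v,m)$ is admissible, and we obtain an algebraic number $\alpha_m=z_{v(m)}$.

The pairs $(v,r^j)$ are admissible as well, for all $j$. Indeed, if $\Lambda_0/k_v$ is unramified of degree a large power of $r$, then $q_0+1$ is divisible by $N$ and by as large a power of $r$ as we like, while the order of $z_v$ modulo $v$ does not change. By Proposition~\ref{prop:admissible} the $r$-adic Kummer character of $z(s)/\alpha_m$ has finite image, so it is trivial. Lemma~\ref{lem:kummer} shows that $\alpha_m/\alpha_1$ is a root of unity.

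Set $\alpha=\alpha_1$ and $K'=K(\alpha)$. We have just seen that $K(\alpha_m,\mu_\infty)=K'(\mu_\infty)$ and $\kappa_{\alpha_m}=\kappa_\alpha$. By Proposition~\ref{prop:admissible} for $(v(m),m)$, the Kummer character of $z(s)/\alpha$ takes at most $2d$ values modulo every $m$. Since $\hat\bZ(1)$ is torsion free, it is trivial. By Lemma~\ref{lem:kummer} we get $z(s)^{w}=\alpha^{w}$ in $\rH^1(K',\hat\bZ(1))$, where $w=w_{K'}$.

The multiplicative group of a $p$-adic field injects into its profinite completion. So at every finite place of $K'$ the value of $z$ at the local point of $s$ is $0$, $\infty$, or a $w$-th root of $\alpha^w$. Proposition~\ref{prop:stoll} completes the proof. \qed

\section{Three real cusps}\label{sec:tripod}

For $T$ itself, extracting roots of $t$ in general leaves the totally real fields. We therefore keep the curve and let the family vary.

\begin{lem}\label{lem:tripod}
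Let $k$ be totally real and let $s$ be a Selmer section of $\pi_1(T/k)$ that is not geometric. Let $v\mid p$ be an odd place, unramified over $\bQ$, such that $x_v\in T$ and $\gamma(x_v)$ is not a root of unity. Then $x_v$ is algebraic. If $\ell\neq p$ is an odd prime modulo which $\mathrm Nv$ has even order, then the $\ell$-adic Kummer character of $\gamma(s)/\gamma(x_v)$ is trivial.
\end{lem}
\begin{proof}
For large $j$ the element $\gamma(x_v)$ is not a $p^j$-th power in the maximal unramified extension $k_v^{\rm nr}$. It does not become one in $k_v^{\rm nr}(\mu_{p^j})$, because $\rH^1\big((\bZ/p^j\bZ)^\ast,\mu_{p^j}\big)=0$ for odd $p$.

Let $e=p^j\ell^i$ with $i\geq0$ and $F=kL^+$. The section $s\otimes F$ lifts to a twist of the torsor of $2e$-th roots of $t$ and $1-t$, whose completion $C$ is adapted. The group
\[
\Gal(k_v(\mu_e)/k_v)=(\bZ/p^j\bZ)^\ast\times\langle\mathrm Nv\rangle\subseteq(\bZ/e\bZ)^\ast
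\]
contains $-1$. By Lemma~\ref{lem:criteria}(2) the places above $v$ are supercuspidal. So $B$ exists by Proposition~\ref{prop:B}, and $y=x_v$ is algebraic by Corollary~\ref{cor:finite}. Fix $\lambda\mid2$.

We claim that $\rho_\lambda$ is absolutely irreducible on every open subgroup. Otherwise it is a sum of two characters on some $\Gal_{F'}$. Their Hodge--Tate weights differ, so their ratio has infinite order, and $\End^0_M(B_{F'})$ has dimension $2$ over $M$ by \cite{Fa}. At a set of odd places of $F'$ of density $1$, the variety $B$ has good reduction and the Frobenius polynomial in $M[X]$ is separable. All these places are rigid. By Corollary~\ref{cor:finite} and Proposition~\ref{prop:stoll} the section $s$ is geometric, contrary to our assumption.

By Lemma~\ref{lem:rigid} and Proposition~\ref{prop:gl2}(2), the representations $s^\ast\cV_\lambda$ and $(\cV_\lambda)_y$ of $\Gal_{F(\zeta,y)}$ become isomorphic on an open normal subgroup. By the claim the intertwining maps form a line, so the two representations differ by a character. By Lemma~\ref{lem:mod2}, the classes of $\gamma(s)$ and $\gamma(y)$ in $\rH^1(F(\zeta,y),\mu_e)$ are equal or inverse to each other. At the given place above $v$ they are equal and nontrivial of odd order. Hence they are equal, and we let $i$ tend to infinity.
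\end{proof}

\begin{prop}\label{prop:tripod}
Let $k$ be a totally real number field and let $U/k$ be a curve with a nonconstant morphism to $T$. Then every Selmer section $s$ of $\pi_1(U/k)$ is geometric.
\end{prop}
\begin{proof}
We may assume $U=T$, and we suppose that $s$ is not geometric. Fix $\bar k\subset\bC$ and embeddings $\bar k\to\bar k_v$. By the symmetry of $T$, Lemma~\ref{lem:tripod} holds for each of
\[
\gamma_1=4t(1-t),\qquad\gamma_2=\frac{4(t-1)}{t^2},\qquad\gamma_3=\frac{-4t}{(1-t)^2}.
\]
The absolute values of any two of these functions determine $|t|$ and $|1-t|$. So they determine $t\in\bC$ up to conjugation.

Consider the odd unramified places $v$ with $x_v\in T$. If two of the $\gamma_i(x_v)$ are roots of unity, then $x_v$ lies in a fixed finite subset of $\bar k$. Otherwise there is a pair $\{i,j\}$ such that neither $\gamma_i(x_v)$ nor $\gamma_j(x_v)$ is a root of unity. Let $v\mid p$ and $v'\mid p'$ be two places with the same pair. Choose a prime $\ell$ that is $1$ modulo a large power of $2$ and a nonresidue modulo $p$ and $p'$. By quadratic reciprocity $\mathrm Nv$ and $\mathrm Nv'$ have even order modulo $\ell$. Lemmas~\ref{lem:tripod} and \ref{lem:kummer} show that $x_v$ and $x_{v'}$ are algebraic, and that $\gamma_i(x_v)/\gamma_i(x_{v'})$ and $\gamma_j(x_v)/\gamma_j(x_{v'})$ are roots of unity. Hence $x_{v'}$ is $x_v$ or its complex conjugate.

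So almost all $x_v$ lie in one finite subscheme of $\bP^1$. By Proposition~\ref{prop:stoll} the section is geometric after all.
\end{proof}

\section{Application: elliptic curves and the Reichardt--Lind curve}\label{sec:app}

\subsection{Functions with divisible fibres}

\begin{thm}\label{thm:fibres}
Let $f$ be a nonconstant regular function on a curve $U/\bQ$. Assume one of the following.
\begin{itemize}
\item[(a)] The fibres of $f$ over three real numbers $b_1<b_2<b_3$ are $2$-divisible, where $b_2\in\bQ$ and $(X-b_1)(X-b_3)\in\bQ[X]$.
\item[(b)] The fibre of $f$ over $0$ is $m$-divisible and that over $1$ is $n$-divisible, where $m,n\geq4$ are even.
\end{itemize}
Then every Selmer section $s$ of $\pi_1(U/\bQ)$ is geometric.
\end{thm}
\begin{proof}
The curve $U$ is hyperbolic by the Riemann--Hurwitz formula. Let $s\otimes\bR$ belong to $x_\infty\in U(\bR)$. Moving $x_\infty$ in its component, we may assume that $f_\infty=f(x_\infty)$ is none of the special values. In each case we give an \'etale cover, always understood to be normalised, whose fibres above $x_\infty$ consist of real points. By Section~\ref{sec:trcovers} the section lifts to a component of this cover over a totally real field, and it suffices to show that the lift is geometric. Let $S$ be the circle $\xi^2+\eta^2=1$, a norm one torus as in Theorem~\ref{thm:torus} over every totally real field.

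(a) We work over the totally real field $\bQ(b_1)$, whose embeddings permute $b_1$ and $b_3$. If $b_1<f_\infty<b_3$, set
\[
\xi=\frac{2f-b_1-b_3}{b_3-b_1},\qquad\eta^2=1-\xi^2 .
\]
This defines an \'etale double cover with real fibres above $x_\infty$, together with a map to $S$. A point of $S$ corresponding to $f=b_2$ is totally real, and $\xi:S\to\mathbb A^1$ is \'etale there. So the fibre of the cover over this point is $2$-divisible, and Theorem~\ref{thm:torus} applies.

Otherwise all $f_\infty-b_i$ have the same sign $\varepsilon$. The equations $u_i^2=\varepsilon(f-b_i)$ define an \'etale cover with real fibres above $x_\infty$. For $i\neq j$ the function $u_i-u_j$ is a unit, since $u_i^2-u_j^2$ is a nonzero constant. The $u_i$ are linearly independent, so $(u_1-u_2)/(u_1-u_3)$ is a nonconstant map to $T$. Now Proposition~\ref{prop:tripod} applies.

(b) If $0<f_\infty<1$, we take the double cover with $\xi=1-2f$ and $\eta^2=1-\xi^2$. Its fibre over $(1,0)\in S$ is $(m/2)$-divisible, and Theorem~\ref{thm:torus} applies.

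Otherwise we may assume $f_\infty>1$ by symmetry. Let $\mathrm T_m$ be the Chebyshev polynomial with $\mathrm T_m(\cos\vartheta)=\cos m\vartheta$, and consider the cover
\[
\mathrm T_m(u)=1-2/f .
\]
Over the $f$-line it has ramification index $m$ above $0$, at most $2$ above $1$ and $\infty$, and it is unramified elsewhere. So it is \'etale over $U$. Its fibre above $x_\infty$ is real because $|1-2/f_\infty|<1$. As $f$ has no pole, $u$ omits the $m/2+1\geq3$ totally real numbers $\cos(2\pi j/m)$. Again Proposition~\ref{prop:tripod} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The hypotheses of Theorem~\ref{thm:fibres} are stable under pullback along nonconstant maps. In cases (1) and (5) the function $f=x$ satisfies (a); in (1) the condition $b<0$ says that $0$ lies between the other two roots. In case (3) the function $f=x^2$ satisfies (a) with the values $-\sqrt b,0,\sqrt b$. In case (2) the function $f=x^4/(x^4-b)$ satisfies (b) with $m=n=4$, and in case (4) the function $f=ax^m$ satisfies (b). The last assertion follows from Lemma~\ref{lem:limit}. \qed

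\begin{rmk}
We needed the base field to be $\bQ$ only so that all real places fall into the same case. For the affine plane curve $ay^2=x^4-b$ over a totally real field $k$, with $b$ totally positive, the case at a real place is decided by the sign of $a$. So all its Selmer sections are geometric if $a$ is totally positive or totally negative. After removing the locus $y=0$ no condition on $a$ is needed, since then $x^2$ omits $\pm\sqrt b$ and Proposition~\ref{prop:tripod} applies over $k(\sqrt b)$.
\end{rmk}

Our results stop short of Conjecture~\ref{conj:SC} for all punctured curves of genus $1$ over $\bQ$. Proposition~\ref{prop:B} requires a totally real field, and for a general elliptic curve we know no totally real cover to which Theorem~\ref{thm:torus} or Proposition~\ref{prop:tripod} applies. The simplest case that we cannot decide is the following.

\begin{ques}
Let $a>0>b$ be rational numbers. Is every Selmer section of the affine plane curve $ay^2=x^4-b$ geometric?
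\end{ques}

\end{document}
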